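# Doubly Robust Estimation Is Optimal in Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper determines how accurately a conditional moment functional can be estimated in polynomial time when its nuisance functions are high-dimensional. We work in the locally linear model used for orthogonal and doubly robust forests, with $d$ target covariates, $p$ controls, and $k$-sparse Lipschitz coefficients. Under the planted clique conjecture, the best polynomial-time rate from $n$ observations is
$$n^{-1/(d+2)}+\min\big\{(k/n)^{2/(d+2)},\ (p/n)^{2/d}\big\},$$
up to factors $n^{o(1)}$, and a doubly robust estimator attains it. In particular, the rate $n^{-1/2}+k/n$ of double machine learning for one treatment coefficient cannot be improved in polynomial time, at any sparsity, once $p\ge n^{1+\epsilon}$. The obstruction is computational: on the class used for the lower bound, exhaustive search is more accurate by a power of $n$, and can come arbitrarily close to the parametric exponent.

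## 1 Introduction

Many targets in causal inference have the form
$$\theta_0(x)=\mathbb E[m(Z;g_0)\mid X=x],\qquad g_0(x,w)=\mathbb E[Y\mid X=x,W=w]. \tag{1}$$
The functional $m$ is known and linear in $g$, the covariate $X$ has fixed dimension $d$, and $W$ contains a treatment and many controls. The leading case is a heterogeneous treatment effect. With $d=0$, the target is an average effect or a regression coefficient.

Chen, Duan, Chernozhukov and Syrgkanis (2024), building on Oprescu, Syrgkanis and Wu (2019), estimate (1) by locally averaging a doubly robust score. The score involves two nuisance functions, the regression and a conditional Riesz representer, which they model as locally linear and $k$-sparse. The error is that of an oracle plus the product of the two nuisance errors. For $d=0$ this product is about $k/n$, which gives the familiar requirement $k\ll\sqrt n$ for inference. That is far stronger than the condition $k\ll n$ needed to learn the nuisances. Can another algorithm avoid the product term?

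The classical lower bounds answer this only when $p$ is very large. For $d=0$, the term $k/n$ is unavoidable if $k\ll\sqrt p$ (Ren et al., 2015; Cai and Guo, 2017; Javanmard and Montanari, 2018). Beyond that point their constructions are detected by a quadratic statistic and yield only $\sqrt p/n$. When $p$ is moderately larger than $n$, they therefore say almost nothing about the range $\sqrt n\ll k\ll n$.

In this paper we answer the question for polynomial-time algorithms. Under the planted clique conjecture, none improves by a power of $n$ on a suitably tuned doubly robust estimator (Theorems 1 and 2). This holds for every $d$, and for both continuous and binary treatments. It holds even if all but $k$ of the controls are independent standard Gaussian noise.

For that class the statement is false without a restriction on computation (Theorem 3). For example, take $d=0$, $k=n^{0.9}$ and $p=n^{1.01}$. Exhaustive search attains error $n^{-0.46}$, whereas the best polynomial-time rate is $n^{-0.1}$.

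The proof links the treatment to the outcome through long chains of latent factors with sparse loadings. Each chain adds about $n^{-1/2}$ to the effect when $d=0$, with a sign equal to the product of the signs of its links. Many chains are needed, so each sign must be hidden up to a polynomially small advantage. We show that any such advantage can be amplified into a reliable test for a planted clique.

Our work relates to two lines of research. The first concerns the limits of debiased estimation (Chernozhukov et al., 2018; Chernozhukov, Newey and Singh, 2022). Balakrishnan, Kennedy and Wasserman (2023) and Jin and Syrgkanis (2025) prove optimality of first-order corrections when only black-box error bounds are available. Their results leave room for methods that exploit structure, and such methods do better under smoothness (Robins et al., 2008; Kennedy et al., 2024). For sparse models, further corrections are studied by Celentano and Montanari (2021) and Chetverikov, Sørensen and Tsyvinski (2026). Our theorem limits the worst-case gain from any such correction when the covariance is unknown. The cost of an unknown covariance in dense regression is studied by Verzelen and Gassiat (2018), Kong and Valiant (2018) and Lu (2026). The first two suggested to us the idea of hiding a functional behind matching low-order moments.

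The second line concerns reductions from planted clique, following Berthet and Rigollet (2013). We use the passage to Gaussian entries of Ma and Wu (2015), and linear maps with completed noise as in Brennan and Bresler (2020). Hardness amplification for planted clique is developed by Hirahara and Shimizu (2024) and Nagda and Raghavendra (2025). From the latter we take the principle that averaging makes a test with no low-degree part very small under the null. Known gaps for sparse prediction involve ill-conditioned designs (Zhang, Wainwright and Jordan, 2014), and Xie and Huang (2026) study computational barriers for linear functionals with general loadings. We know of no earlier gap for a single coefficient in a well-conditioned sparse model.

Section 2 states the model. Section 3 describes the estimator and the hard distributions, and Section 4 gives the main results. All proofs are in the Appendix.

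## 2 Problem Statement

We observe $n$ independent copies of $Z=(Y,X,W)$, with $X\in[0,1]^d$ and $W\in\mathbb R^{p+1}$, and estimate $\theta_0(x)$ at a fixed point $x$. When $d=0$ there is no $X$, and every neighborhood of $x$ contains the whole sample. By linearity, $m(Z;w\mapsto w^\top\nu)=\tilde m(Z)^\top\nu$ for a known vector $\tilde m(Z)$. Set
$$\Sigma(x)=\mathbb E[WW^\top\mid X=x],\qquad \nu_\alpha(x)=\Sigma(x)^{-1}\mathbb E[\tilde m(Z)\mid X=x].$$
Then $w^\top\nu_\alpha(x)$ is the conditional Riesz representer projected onto linear functions.

**Assumption 1 (Locally Sparse Model).** For a fixed constant $\Lambda\ge10$, the following hold at every point of $[0,1]^d$.

1. The density of $X$ lies in $[\Lambda^{-1},\Lambda]$, and $\Sigma(x)\succeq\Lambda^{-1}I$. Given $X=x$, every unit-norm linear combination of $(Y,W,\tilde m(Z))$ has sub-Gaussian norm at most $\Lambda$.
2. The regression is $g_0(x,w)=w^\top\nu_g(x)$. Both $\nu_g(x)$ and $\nu_\alpha(x)$ have at most $k$ nonzero entries.
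3. The maps $\nu_g$, $\nu_\alpha$ and $\theta_0$ are $\Lambda$-Lipschitz.

Call this class $\mathcal P$. It is a sub-Gaussian, well-conditioned version of the locally linear model of Chen et al. (2024).

In both examples below, $W=(D,\tilde X)$ consists of a treatment and $p$ controls, and $\tilde m=e_1$. Thus $\theta_0(x)$ is the coefficient of $D$.

**Example 1 (Conditional Average Marginal Effect).** Given $X$, the vector $(Y,D,\tilde X)$ is centered Gaussian. For $d=0$ this is the standard setting of the debiased Lasso.

**Example 2 (Conditional Average Treatment Effect).** The treatment takes values $\pm1$, and its propensity score is logistic in $\tilde X$ with a $k$-sparse coefficient depending on $X$. Under unconfoundedness the treatment effect is $2\theta_0(x)$.

Fix either example. Let $\mathcal P^\circ\subset\mathcal P$ consist of the laws of that type with two further properties:

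* Outside a set of at most $k$ controls, the controls are independent $N(0,1)$ variables, independent of all other variables.
* The second-moment matrix $\Gamma(x)$ of $(D,Y,\tilde X)$ given $X=x$ has eigenvalues in $[1/2,2]$, and each of its rows is 1-Lipschitz in $x$.

We take $p=n^a$ and $k=n^b$ for fixed rational exponents with $0<b<1$ and $b\le a$, ignoring rounding. When $d=0$ we exclude $a=1$. Define
$$h_n=\min\big\{(k/n)^{1/(d+2)},(p/n)^{1/d}\big\},\qquad \varrho_n=n^{-1/(d+2)}+h_n^2. \tag{2}$$
For $d=0$, read $(p/n)^{1/d}$ as $0$ if $a<1$ and as $\infty$ if $a>1$.

**Assumption 2 (Planted Clique).** Fix any $\zeta\in(0,1/2)$. Consider testing the random graph $G(M,1/2)$ against the same graph with a clique planted on $\lceil M^{1/2-\zeta}\rceil$ uniformly chosen vertices. No randomized polynomial-time test has both error probabilities tending to zero.

As is customary, real arithmetic and draws of uniform or Gaussian variables count as elementary operations. See Ma and Wu (2015) for the discretized formulation.

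**Notations.** We write $\|\cdot\|$ for the Euclidean and operator norms. Distances on $[0,1]^d$ are in the maximum norm. Constants $c,C$ depend only on quantities that are fixed as $n$ grows. The symbols $O_p$ and $o_p$ are uniform over the class in question.

## 3 Doubly Robust Estimation and Its Hard Instances

### 3.1 Doubly Robust Estimation

The debiased score is
$$\psi(Z;\nu_g,\nu_\alpha)=\tilde m(Z)^\top\nu_g+(W^\top\nu_\alpha)(Y-W^\top\nu_g).$$
Split the sample into three equal parts. The two nuisances are fitted on separate parts, as in Newey and Robins (2018).

**First step.** To estimate $\nu_g(x)$, take the observations of the first part within distance $h$ of $x$. Divide them into $T=\lceil\log^2n\rceil$ equal batches, and let $\mathbb E_j$ denote the average over batch $j$. With $\xi=WY$ and $\nu^{(0)}=0$, iterate
$$\nu^{(j)}=\mathcal T\Big(\nu^{(j-1)}+\Lambda^{-2}\,\mathbb E_j\big[\xi-WW^\top\nu^{(j-1)}\big]\Big), \tag{3}$$
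and set $\hat\nu_g=\nu^{(T)}$. Obtain $\hat\nu_\alpha$ in the same way from the second part, with $\xi=\tilde m(Z)$. There are two versions.

* *Sparse version*, used if $h_n=(k/n)^{1/(d+2)}$. Here $h=h_n$, and $\mathcal T$ keeps the $C_0k$ entries of largest magnitude, for a large constant $C_0$. This is iterative hard thresholding (see Jain, Tewari and Kar, 2014).
* *Dense version*, used otherwise. Here $h=\max\{h_n,n^{-1/(d+2)}\}\log^3n$, and $\mathcal T$ is the identity.

**Second step.** On the third part, compute
$$\hat\theta(x)=\sum_iK_i\,\psi(Z_i;\hat\nu_g,\hat\nu_\alpha). \tag{4}$$
The weights $K_i$ are nonnegative, sum to one, and vanish beyond distance $h$ from $x$. They may depend on the target covariates of the third part and on independent randomness, such as trees grown on other data. The *box weights* are equal weights on the points within distance $n^{-1/(d+2)}$ of $x$.

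### 3.2 Chains of Latent Factors

Fix an even integer $L$ and $\zeta\in(0,1/4)$. For a large integer $N$, let $\kappa=N^{-2\zeta}$, and let $\mathcal I_N$ be the set of integers in $[N^{1/2-\zeta}/3,\,N^{1/2}]$.

A *chain* of width $t\in\mathcal I_N$ consists of signs $\sigma_1,\dots,\sigma_L$ and loadings $v_1,\dots,v_L\in\mathbb R^p$. The loadings have uniformly random disjoint supports of size $t$, with independent entries $\pm t^{-1/2}$ of equal probability. The *parity* of the chain is $\pi=\prod_l\sigma_l$.

For each observation, draw independently $U\sim N(0,I_p)$, standard normal variables $Y,F_1,\dots,F_{L-1}$, and a treatment $D$. The treatment is standard normal in Example 1 and a uniform sign in Example 2. The chain contributes the vector
$$\Xi=\sum_{l=1}^L(F_{l-1}+\sigma_lF_l)\,v_l,\qquad F_0=N^{-1/4}D,\quad F_L=N^{-1/4}Y.$$

Now superpose $B$ chains with independent loadings and independent factors $F_1,\dots,F_{L-1}$, sharing $D$ and $Y$. Draw $X$ uniformly and independently, and set
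$$\tilde X=U+\kappa\,\chi(X)\sum_{j=1}^B\Xi_j,\qquad \chi(x')=\big(1-\|x'-x\|_\infty/h\big)_+ . \tag{5}$$
For $d=0$ we take $\chi=1$. This construction only specifies a joint law. The same law arises by drawing the controls first, then the treatment, and then the outcome.

**Proposition 1 (Parity Determines the Effect).** Fix $\eta\in(0,1)$, with $\eta<a-1$ if $d=0$. Let $h=n^{-\eta}h_n$ and suppose that $h^2\ge n^{-1/(d+2)}$. Take
$$2^{d+1}nh^d\le N\le2^{d+2}nh^d,\qquad \zeta=\frac{\eta}{16L},\qquad B=\lfloor h^2\sqrt N\rfloor.$$
With probability $1-o(1)$ over the loadings, uniformly in $t\in\mathcal I_N$, the following holds for all choices of signs. The law (5) belongs to $\mathcal P^\circ$, and if every chain has the same parity $\pi$, then
$$\pi\,\theta_0(x)\ge n^{-\eta}h^2.$$

**Proposition 2 (Parity Is Hidden).** Fix $\delta>0$, an even $L\ge12/\delta$, and $\zeta\in(0,1/4)$. Let $N^{1+\delta}\le p\le N^{O(1)}$. Draw one chain with independent uniform signs, and then $N$ observations $(D,Y,U+\kappa\Xi)$.

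Suppose a randomized polynomial-time algorithm, given $t$ and these observations, outputs $f\in\{0,1\}$ with
$$\mathbb E[\pi f]\ge1/N$$
for all large $N$ and all $t\in\mathcal I_N$. Then Assumption 2 is false.

## 4 Theoretical Results

### 4.1 Convergence Rate

**Theorem 1 (Rate of the Doubly Robust Estimator).** Uniformly over $\mathcal P$, the estimator (4) satisfies
$$\hat\theta(x)=\sum_iK_i\,\psi\big(Z_i;\nu_g(X_i),\nu_\alpha(X_i)\big)+O_p(h_n^2\log^6n)+o_p\big(\|K\|+n^{-1/(d+2)}\big).$$
With box weights it runs in polynomial time, and
$$\hat\theta(x)-\theta_0(x)=O_p(\varrho_n\log^6n).$$

The first term is the oracle average. The second is the price of estimating the nuisances.

### 4.2 Optimality in Polynomial Time

Our main result is that every polynomial-time estimator pays this price.

**Theorem 2 (Polynomial-Time Lower Bound).** Suppose Assumption 2 holds, and fix either example and any $\epsilon>0$. No randomized polynomial-time estimator $\tilde\theta$ satisfies
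$$\sup_{P\in\mathcal P^\circ}P\big(|\tilde\theta-\theta_0(x)|\ge n^{-\epsilon}\varrho_n\big)\le\tfrac13\quad\text{for all large }n. \tag{6}$$

Thus $\varrho_n$ is the polynomial-time minimax rate, up to $n^{o(1)}$, on every class between $\mathcal P^\circ$ and $\mathcal P$. Taking midpoints gives the same bound for the length of uniformly valid confidence intervals. Comparing the terms in (2) gives the threshold for oracle behavior.

**Corollary 1 (Oracle Threshold).** If $b<1/2$ or $a<(d+4)/(2d+4)$, the estimator with box weights equals the oracle average up to $o_p(n^{-1/(d+2)})$. If $b>1/2$ and $a>(d+4)/(2d+4)$, then under Assumption 2 every polynomial-time estimator misses the oracle rate by a power of $n$.

The same hard distributions apply to other parameters.

**Corollary 2 (Other Functionals).** Suppose Assumption 2 holds, with $d=0$, $a>1$ and $b>1/2$. Consider Gaussian data with covariance eigenvalues in $[1/2,2]$. No polynomial-time estimator has, uniformly, error below $n^{-\epsilon}k/n$ with probability at least $5/6$ for any of the following:

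* an entry of a precision matrix with $k$-sparse rows;
* the conditional covariance of two responses whose regressions are $k$-sparse;
* the noise variance of a $k$-sparse regression.

### 4.3 Estimation without a Computational Constraint

**Theorem 3 (Faster Rates by Exhaustive Search).** The following hold uniformly over $\mathcal P^\circ$.

(a) Let $d=0$ and $a>1$. For every fixed integer $q\ge1$, some estimator has error
$$O_p\Big((k\log p/n)^{(q+1)/2}+n^{-1/2}(p/n)^{(q-1)/2}\Big).$$

(b) Let $d\ge1$ and $\max\{b,\frac{d+4}{2d+4}\}<a\le\frac{2+db}{d+2}$. Some estimator has error $O_p(n^{-c}\varrho_n)$ with $c>0$.

With $q=2$, part (a) beats $\varrho_n$ by a power of $n$ whenever $b>a/2$. This is the whole range beyond the classical lower bounds. For any $b<1$, taking $q$ large and then $a$ close to one brings the exponent arbitrarily close to $1/2$, while the polynomial-time exponent remains $\min\{1/2,1-b\}$. Part (b) gives a gap for conditional effects, for every $b>1/2$ and a nonempty range of $a$.

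## 5 Conclusion

We found the optimal polynomial-time exponent for conditional moment functionals with locally sparse nuisances. A doubly robust estimator attains it. Higher-order corrections can be more accurate, but under the planted clique conjecture no polynomial-time implementation retains that gain in the worst case.

The result concerns exponents, so logarithmic factors remain open. It also leaves out the boundary $p\asymp n$ for $d=0$, and targets that are smoother than their nuisances.

# Appendix

## A.1 Technical Tools

**Hoeffding decomposition.** A bounded function $f$ of $p$ independent random vectors can be written pointwise as $f=\sum_{E\subseteq[p]}f_E$. The component $f_E$ is bounded, depends only on the vectors indexed by $E$, and integrates to zero in each of them. In particular the components are orthogonal.

**Reverse hypercontractivity (Borell, 1982).** Let $\mathbf Z,\mathbf Z'$ be independent standard Gaussian arrays. For $u\ge0$, put $T_\rho u(z)=\mathbb E\,u(\rho z+\sqrt{1-\rho^2}\,\mathbf Z')$. If $q<r<1$ and $0\le\rho\le\sqrt{(1-r)/(1-q)}$, then $\|T_\rho u\|_q\ge\|u\|_r$. We use $q=-1$ and $r=\rho=1/2$. For $0\le u\le1$ this gives
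$$\mathbb E\big[1/T_{1/2}u(\mathbf Z)\big]\le\big(\mathbb E\sqrt{u(\mathbf Z)}\big)^{-2}\le\big(\mathbb E\,u(\mathbf Z)\big)^{-2}. \tag{7}$$

## A.2 Proofs

### A.2.1 Proof of Proposition 1

The definition of $h$ and the condition $h^2\ge n^{-1/(d+2)}$ give
$$\sqrt n\le N\le Cn,\qquad N/p\le Cn^{-\eta},\qquad h^4N\ge1,\qquad h^2N\le Cn^{-2\eta}k. \tag{8}$$
Hence $1\le B\le\sqrt N$ and $h^2/2\le B/\sqrt N\le h^2$. The union $J$ of the supports of all loadings has size at most $BLt\le Lh^2N=o(k)$.

*The loadings.* Let $V$ be the $p\times BL$ matrix of loadings. Loadings in one chain are orthonormal, and loadings in different chains satisfy $\mathbb E(v^\top v')^2=1/p$. Therefore
$$\mathbb E\|V^\top V-I\|_F^2\le B^2L^2/p\le Cn^{-\eta}.$$
The number of chains using a given coordinate is binomial with mean at most one, so it reaches $j$ with probability at most $1/j!$. With probability $1-o(1)$, we thus have
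$$\|V^\top V-I\|\le n^{-\eta/3},\qquad \max_u\|V_{u\cdot}\|^2\le\frac{\log n}{t}\le3N^\zeta h^2\log n. \tag{9}$$
We work on this event.

*The regression.* Condition on $X=x'$ and write $\tau=\kappa\chi(x')$. Then
$$\tilde X=U+\tau V\big(HF+A(D,Y)^\top\big).$$
Here $F$ collects the internal factors of all chains, and $H$ is block diagonal with $\|H\|\le2$. The two columns of $A$ are
$$A_1=N^{-1/4}\sum_je_{j,1},\qquad A_2=N^{-1/4}\sum_j\sigma_{j,L}\,e_{j,L},$$
so $\|A\|\le h$. Put
$$\Psi=I+\tau^2VHH^\top V^\top,\qquad R=\tau\Psi^{-1}VA,\qquad Q=\tau^2A^\top V^\top\Psi^{-1}VA.$$
Given $(D,Y)$, the controls are Gaussian with mean $\tau VA(D,Y)^\top$ and covariance $\Psi$. In either example,
$$\Gamma(x')^{-1}=\begin{pmatrix}I_2+Q&-R^\top\\-R&\Psi^{-1}\end{pmatrix}.$$
Completing the square in $Y$ shows that its regression on $(D,\tilde X)$ is linear. Taking the Schur complement of the $Y$ entry gives $\Sigma(x')^{-1}$. With $R_1,R_2$ the columns of $R$, we obtain
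$$\nu_g=\frac{(-Q_{12},\,R_2)}{1+Q_{22}},\qquad \nu_\alpha=(1+Q_{11},\,-R_1)+Q_{12}\,\nu_g,\qquad \theta_0=\frac{-Q_{12}}{1+Q_{22}}. \tag{10}$$

*Membership in $\mathcal P^\circ$.* The controls outside $J$ are pure noise, and $R$ vanishes outside $J$. Hence both vectors in (10) are $k$-sparse. Also $\|\Gamma(x')-I\|=O(\kappa)$, which gives the eigenvalue and sub-Gaussian bounds.

In Example 2, the controls given $(X,D)$ are Gaussian with means $\pm\tau VA_1$ and a common covariance. The propensity score is therefore logistic, with coefficient supported on $J$.

The map $x'\mapsto\tau$ is $(\kappa/h)$-Lipschitz. The derivatives of $R$ and $Q$ in $\tau$ have norm $O(h)$, so the maps in (10) are $O(\kappa)$-Lipschitz. The nonconstant blocks of $\Gamma$ are $\tau VA$, its transpose, and $I+\tau^2V(HH^\top+AA^\top)V^\top$. Each row therefore has derivative $O(h+\max_u\|V_{u\cdot}\|)$ in $\tau$. By (9), its Lipschitz constant is $O(\kappa N^{\zeta/2}\sqrt{\log n})=o(1)$.

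*The effect.* At $x'=x$ we have $\tau=\kappa$, and
$$V^\top\Psi^{-1}V=\big((V^\top V)^{-1}+\kappa^2HH^\top\big)^{-1}=(I+\kappa^2HH^\top)^{-1}+O(n^{-\eta/3})$$
in operator norm. The block of $I+\kappa^2HH^\top$ for one chain is tridiagonal. Its off-diagonal entries are $\kappa^2\sigma_1,\dots,\kappa^2\sigma_{L-1}$, and its determinant is $1+o(1)$.

Since $L$ is even, Cramer's rule shows that the $(1,L)$ entry of the inverse block is $-(1+o(1))\kappa^{2L-2}\prod_{l<L}\sigma_l$. If every parity equals $\pi$, then
$$Q_{12}=-(1+o(1))\,\pi\,\kappa^{2L}B/\sqrt N+O(h^2n^{-\eta/3}).$$
Now $\kappa^{2L}=N^{-\eta/4}\ge cn^{-\eta/4}$, so the first term dominates. Since $Q_{22}=o(1)$, we get $\pi\theta_0(x)\ge ch^2n^{-\eta/4}\ge n^{-\eta}h^2$ for large $n$. ∎

### A.2.2 Proof of Proposition 2

We build a test for a clique of size $\lceil M^{1/2-\zeta}\rceil$ in a graph on $M$ vertices. Put $N=\lfloor M/2\rfloor$ and $\mu=1/\log N$.

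**Step 1: a Gaussian input.** Take the $N\times N$ adjacency block between two fixed disjoint sets of vertices. Its entries are independent fair bits, except that in the planted case they equal one on a set $S\times S'$. With probability $1-o(1)$, both $|S|$ and $|S'|$ lie in $\mathcal I_N$.

Let $\varphi_u$ be the $N(u,1)$ density. Replace each one by a draw from $\varphi_{2\mu}$. Replace each zero by a draw from the density proportional to $(2\varphi_0-\varphi_{2\mu})_+$, obtained by rejection sampling from $\varphi_0$.

The function $2\varphi_0-\varphi_{2\mu}$ integrates to one and is negative only beyond $(\log2)/(2\mu)$. Its negative part thus has mass at most $e^{-c\log^2N}$. Up to total variation $o(1)$, the resulting matrix is
$$\mathbf A_0=\mathbf Z\quad\text{(null)},\qquad \mathbf A_0=2\mu\,1_S1_{S'}^\top+\mathbf Z\quad\text{(planted)}, \tag{11}$$
with $\mathbf Z$ standard Gaussian. It suffices to distinguish these two cases for every fixed $S,S'$ with sizes in $\mathcal I_N$.

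**Step 2: from a matrix to a sample.** Fix a *guess* $(\ell,t,i)\in\mathcal I_N^2\times[N]$. Call it correct if $\ell=|S|$, $t=|S'|$ and $i\in S$. There are at most $N^2$ guesses. Make the following independent auxiliary draws:

* vectors $\mathbf D,\mathbf Y\in\mathbb R^N$ of treatments and outcomes, distributed as in Section 3.2;
* standard Gaussian $N\times N$ matrices $\mathbf G_1,\dots,\mathbf G_{L-1}$;
* uniform signs $\sigma_l$ and $\varepsilon_{l,u}$, for $l\in[L]$ and $u\in[N]$;
* a uniform injection $\iota:[L]\times[N]\to[p]$.

Set
$$\mathbf G_0=\sqrt\ell\,N^{-1/4}\mathbf De_i^\top,\qquad \mathbf G_L=\sqrt\ell\,N^{-1/4}\mathbf Ye_i^\top,\qquad \mathbf C_l=\frac{\kappa}{\mu\sqrt{\ell t}}(\mathbf G_{l-1}+\sigma_l\mathbf G_l).$$
Define a linear map $\mathcal L:\mathbb R^{N\times N}\to\mathbb R^{N\times p}$ as follows. Column $\iota(l,u)$ of $\mathcal L\mathbf A$ is $\varepsilon_{l,u}\mathbf C_l\mathbf Ae_u$, and all other columns are zero.

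Let $\mathcal E$ be the event that $\|\mathbf G_l\|\le3\sqrt N$ for $0\le l\le L$. It fails with probability at most $e^{-cN}$, and it does not involve the signs or $\iota$. On $\mathcal E$, with respect to Frobenius norms,
$$\|\mathcal L\|^2\le\sum_l\|\mathbf C_l\|^2\le L\,(18\,\kappa N^\zeta\log N)^2\longrightarrow0.$$
Given an input $\mathbf A$, on $\mathcal E$ we can therefore draw
$$\tilde{\mathbf X}\sim N(\mathcal L\mathbf A,\ I-\mathcal L\mathcal L^\top)$$
and run the algorithm on $(t,\mathbf D,\mathbf Y,\tilde{\mathbf X})$. With $\pi=\prod_l\sigma_l$, define
$$\Phi(\mathbf A)=\mathbb E[\pi f\,1_{\mathcal E}\mid\mathbf A]\in[-1,1].$$
If $\mathbf A=\bar{\mathbf A}+\mathbf Z$ for a fixed matrix $\bar{\mathbf A}$, then conditionally on the auxiliary draws,
$$\tilde{\mathbf X}\sim N(\mathcal L\bar{\mathbf A},\,I). \tag{12}$$

**Step 3: $\Phi$ is very small under the null.** Fix $(\mathbf D,\mathbf Y)$ and average $f$ over its own randomness. This gives a $[0,1]$-valued function of the $p$ columns of $\tilde{\mathbf X}$. Let $\sum_Ef_E$ be its Hoeffding decomposition with respect to independent standard Gaussian columns. The components do not depend on $\iota$ or on the signs.

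Let $I_l=\iota(\{l\}\times[N])$ and $I_*=\bigcup_lI_l$. For every input $\mathbf A$, two kinds of component contribute nothing to $\Phi(\mathbf A)$.

* Suppose $E\not\subseteq I_*$. The columns outside $I_*$ are standard Gaussian and independent of all the others. Hence $f_E$ has conditional mean zero.
* Suppose $E\cap I_l=\emptyset$ for some $l$. The part of $\mathcal L$ that produces the columns outside $I_l$ does not involve $\sigma_l$. Neither does the conditional law of those columns. Hence averaging $\pi f_E$ over $\sigma_l$ gives zero.

It follows that $\Phi(\mathbf A)=\mathbb E[\pi f^*1_{\mathcal E}\mid\mathbf A]$, where $f^*$ is the sum of $f_E$ over the sets $E\subseteq I_*$ that meet every $I_l$. Each such set has at least $L$ elements.

Now take $\mathbf A=\mathbf Z$. By (12), $\tilde{\mathbf X}$ is standard Gaussian given the auxiliary draws. Also $\mathbb P(E\subseteq I_*)\le(LN/p)^{|E|}$. Jensen's inequality and orthogonality give, for every guess,
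$$\mathbb E\,\Phi(\mathbf Z)^2\le\sum_{|E|\ge L}\mathbb P(E\subseteq I_*)\,\mathbb Ef_E^2\le(LN/p)^L\le CN^{-12}. \tag{13}$$

**Step 4: $\Phi$ is larger on average in the planted case.** Let the guess be correct, and put
$$\mathbf F_l=\mathbf G_l1_S/\sqrt\ell,\qquad v_l=t^{-1/2}\sum_{u\in S'}\varepsilon_{l,u}\,e_{\iota(l,u)}.$$
Then $\mathbf F_0=N^{-1/4}\mathbf D$ and $\mathbf F_L=N^{-1/4}\mathbf Y$. The vectors $\mathbf F_1,\dots,\mathbf F_{L-1}$ are independent and standard Gaussian. The $v_l$ have the law of the loadings of a chain, independently of the factors and of $\sigma$. Moreover,
$$\mathcal L(\mu1_S1_{S'}^\top)=\kappa\sum_l(\mathbf F_{l-1}+\sigma_l\mathbf F_l)\,v_l^\top.$$
By (12), the signs and the sample have the joint law in the proposition, apart from the event $\mathcal E^c$. Hence
$$\mathbb E\,\big|\Phi(\mu1_S1_{S'}^\top+\mathbf Z)\big|\ge\frac1N-e^{-cN}\ge\frac1{2N}. \tag{14}$$

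**Step 5: amplification.** The mean in (14) might come from rare inputs, so we smooth once more. Define
$$\bar\Phi(\mathbf A_0)=\mathbb E_{\mathbf Z'}\Big|\Phi\Big(\tfrac12\mathbf A_0+\tfrac{\sqrt3}2\mathbf Z'\Big)\Big|.$$

Under the null in (11), the bound (13) gives $\mathbb E\bar\Phi\le CN^{-6}$. By Markov's inequality and a union bound, $\bar\Phi\le N^{-3}/4$ for all guesses, with probability $1-O(1/N)$.

In the planted case, fix a correct guess and let $u(z)=|\Phi(\mu1_S1_{S'}^\top+z)|$. Then $\bar\Phi(\mathbf A_0)=T_{1/2}u(\mathbf Z)$. By (7) and (14), $\mathbb E[1/\bar\Phi]\le4N^2$. Thus $\bar\Phi\ge N^{-3}$ with probability at least $1-4/N$.

Finally, estimate $\bar\Phi$ for each guess by simulation. Use $N^7$ independent draws of $\mathbf Z'$, and for each of them estimate $\Phi$ from $N^7$ independent runs of Step 2. The inner averaging causes bias at most $N^{-7/2}$. By Hoeffding's inequality, all the estimates are within $N^{-3}/5$ of their targets with probability $1-o(1)$.

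Declare a clique if some estimate exceeds $N^{-3}/2$. This test runs in polynomial time, and both of its error probabilities tend to zero. ∎

### A.2.3 Proof of Theorem 1

Condition on the numbers of observations within distance $h$ of $x$. With probability $1-o(1)$, the batch size satisfies $s\asymp nh^d/\log^2n$. The batches are independent samples from the conditional law on this neighborhood. Write $\bar{\mathbb E}$ for expectation under that law, and $\bar\Sigma=\bar{\mathbb E}\,\Sigma(X)$.

Let $\nu(\cdot)$ be either nuisance coefficient, and put $\Delta_j=\nu^{(j)}-\nu(x)$. Assumption 1 gives $\|\nu(x)\|\le C$. Since $\mathbb E[\xi\mid X]=\Sigma(X)\nu(X)$, the argument of $\mathcal T$ in (3) differs from $\nu(x)$ by
$$(I-\Lambda^{-2}\bar\Sigma)\Delta_{j-1}+\Lambda^{-2}(\beta+\omega_j),\qquad \beta=\bar{\mathbb E}\big[\Sigma(X)(\nu(X)-\nu(x))\big]. \tag{15}$$
Here $\|I-\Lambda^{-2}\bar\Sigma\|\le1-\Lambda^{-3}$ and $\|\beta\|\le Ch$. Given the earlier batches, $\omega_j$ is an average of $s$ independent centered vectors. Their unit-norm linear combinations have sub-exponential norm at most $C(1+\|\Delta_{j-1}\|)$.

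For $x'$ within distance $h$ of $x$, define the remainder
$$\mathcal R(x')=\big(\hat\nu_\alpha-\nu_\alpha(x')\big)^\top\Sigma(x')\big(\hat\nu_g-\nu_g(x')\big).$$

*Sparse version.* For any vector $z$, let $E$ be the union of the coordinates kept by $\mathcal T$ and the support of $\nu(x)$. Then
$$\|\mathcal Tz-\nu(x)\|\le\big(1+(C_0-1)^{-1/2}\big)\|(z-\nu(x))_E\|.$$
This is immediate if $\mathcal T$ keeps every coordinate. Otherwise, $\mathcal Tz-z_E$ has at most $k$ nonzero entries. Each is no larger in magnitude than any of the at least $(C_0-1)k$ kept entries outside the support of $\nu(x)$, which gives the bound.

By Bernstein's inequality, with probability $1-o(1)$,
$$\|\omega_j\|_\infty\le C(1+\|\Delta_{j-1}\|)\sqrt{\log n/s}\quad\text{for all }j.$$
Also $k\log n/s\asymp h^2\log^3n\to0$. For large $C_0$, we conclude that $\|\Delta_j\|\le(1-c)\|\Delta_{j-1}\|+Ch\log^{3/2}n$. Hence $\|\Delta_T\|\le Ch\log^{3/2}n$ and $|\mathcal R(x')|\le Ch_n^2\log^3n$.

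*Dense version.* The choice of $h$ gives $p/s\to0$ and $\sqrt p/s=o(n^{-1/(d+2)})$. Recursion (15) is now linear, and the $\omega_j$ are martingale differences with
$$\mathbb E[\omega_j\omega_j^\top]\preceq C(1+\mathbb E\|\Delta_{j-1}\|^2)I/s.$$
Thus $\mathbb E\|\Delta_j\|^2\le C+C(p/s)(1+\max_{i<j}\mathbb E\|\Delta_i\|^2)$, which is bounded by induction. Consequently
$$\|\mathbb E\Delta_T\|\le Ch,\qquad \operatorname{Cov}(\Delta_T)\preceq CI/s.$$
In particular $\|\Delta_T\|=o_p(1)$. The two fits are independent, so
$$\big(\mathbb E\,\mathcal R(x')^2\big)^{1/2}\le C\big(h^2+h/\sqrt s+\sqrt p/s\big)\le Ch_n^2\log^6n+o(n^{-1/(d+2)}). \tag{16}$$

*The final average.* Condition on the fits, the weights, and the target covariates of the third part. The estimated score minus the true score at $Z_i$ has mean $-\mathcal R(X_i)$. Its variance is $o_p(1)$, uniformly over the points with positive weight. These differences are independent, so their weighted sum is $-\sum_iK_i\mathcal R(X_i)+o_p(\|K\|)$. The weights are independent of the fits, so the bounds above prove the expansion.

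The true score has conditional mean $\theta_0(X_i)$ and bounded conditional variance. For box weights, both the Lipschitz bias and $\|K\|$ are $O_p(n^{-1/(d+2)})$. ∎

### A.2.4 Proof of Theorem 2

Suppose that $\tilde\theta$ runs in polynomial time and satisfies (6). Choose a rational $\eta\in(0,1)$ with $\eta\le\epsilon/4$. If $d=0$ and $a>1$, also require $\eta<a-1$. Put $h=n^{-\eta}h_n$ and $h_0=n^{-1/(d+2)}$.

*Case 1: $h^2<h_0$.* Then $n^{-\epsilon}\varrho_n=o(h_0)$. Let $X$ be uniform, let $D$ be as in Section 3.2, and let all controls be pure noise. Take $Y=\theta_0(X)D+N(0,1)$ with
$$\theta_0(x')=\pm c\,(h_0-\|x'-x\|_\infty)_+.$$
For small $c$, both laws are in $\mathcal P^\circ$. The Kullback–Leibler divergence between the two samples is at most $Cc^2nh_0^{d+2}=Cc^2$. Their total variation distance is then below $1/3$, which contradicts (6).

*Case 2: $h^2\ge h_0$.* Take an even $L\ge24/\eta$, and set $\delta=\eta/2$ and $\zeta=\eta/(16L)$. The quantity $nh^d$ is a fixed positive power of $n$. So for every large $N$ we can choose $n$ with $2^{d+1}nh^d\le N\le2^{d+2}nh^d$. By (8), $n$ and $p$ are polynomial in $N$, and $p\ge N^{1+\delta}$.

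Fix $t\in\mathcal I_N$ and let $B=\lfloor h^2\sqrt N\rfloor$. Let $P_j$ be the law of a sample of size $n$ from (5), averaged over the chains, when the first $j$ chains have parity $+1$ and the rest have parity $-1$. The signs are uniform subject to these parities.

For large $n$,
$$n^{-\epsilon}\varrho_n\le2n^{-2\eta}h^2<n^{-\eta}h^2.$$
Proposition 1 and (6) therefore give
$$P_B(\tilde\theta>0)-P_0(\tilde\theta>0)\ge\tfrac13-o(1)\ge\tfrac14. \tag{17}$$

Given $N$ observations from a single chain, define $f$ as follows.

1. Choose $j\in[B]$ uniformly. Draw $B-1$ further chains, of which $j-1$ have parity $+1$ and the others have parity $-1$. Add $\kappa$ times their contributions to the controls, using the observed $D$ and $Y$.
2. Draw $X_1,\dots,X_n$ uniformly. If more than $N$ of them have $\chi(X_i)>0$, output zero. This has probability at most $e^{-cN}$, since the expected count is at most $N/2$.
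3. Assign a distinct observation to each point with $\chi(X_i)>0$. Replace its controls $\tilde X$ by $\chi(X_i)\tilde X+\sqrt{1-\chi(X_i)^2}\,U'$, with a fresh $U'\sim N(0,I_p)$. At the other points, draw $(D,Y,U)$ afresh.
4. Run the estimator and output $f=1\{\tilde\theta>0\}$.

Apart from the event in item 2, the simulated sample has law $P_j$ if the input chain has parity $+1$, and law $P_{j-1}$ otherwise. Averaging over $j$ telescopes. By (17) and $B\le\sqrt N$,
$$\mathbb E[\pi f]\ge\frac{P_B(\tilde\theta>0)-P_0(\tilde\theta>0)}{2B}-e^{-cN}\ge\frac1N.$$
By Proposition 2, this contradicts Assumption 2. ∎

### A.2.5 Proof of Corollary 2

For small $\eta$, Case 2 above applies with Example 1. That argument uses only the ability to determine the sign of $Q_{12}$ with probability at least $2/3$, where $|Q_{12}|\ge n^{-3\eta}k/n$.

The precision matrix has $k$-sparse rows, and its $(D,Y)$ entry is $Q_{12}$. The conditional covariance of $D$ and $Y$ given $\tilde X$ is
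$$\big((I_2+Q)^{-1}\big)_{12}=-(1+o(1))Q_{12}.$$
It also equals half the difference of the noise variances in the regressions of $(D+Y)/\sqrt2$ and $(D-Y)/\sqrt2$ on $\tilde X$. Both regressions are supported on $J$. An estimator of the stated accuracy for any of the three parameters, applied at most twice, would therefore determine the sign. ∎

### A.2.6 Proof of Theorem 3

*A pilot by exhaustive search.* Consider a sub-Gaussian vector whose second-moment matrix $\Gamma$ differs from $I$ only on a principal submatrix of size $k+2$. Let $S_0$ be the empirical second-moment matrix of $s$ observations, and suppose $r=\sqrt{k\log p/s}\to0$.

Bernstein's inequality, a net on each sparse sphere, and a union bound give
$$\max_{|E|\le2k+4}\|(S_0-\Gamma)_{EE}\|\le Cr$$
with probability $1-o(1)$. Let $\hat\Gamma$ minimize the left side over all symmetric matrices with the stated structure. The difference $\hat\Gamma-\Gamma$ is supported on a principal submatrix of size at most $2k+4$. Hence $\|\hat\Gamma-\Gamma\|\le2Cr$. We condition on such a pilot below.

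*Part (a).* Split the sample into $q+1$ equal folds, with second-moment matrices $S_0,\dots,S_q$ of $(D,Y,\tilde X)$. Compute the pilot from $S_0$, and set
$$\tilde\Omega=\sum_{j=0}^q(I-\hat\Gamma^{-1}S_1)\cdots(I-\hat\Gamma^{-1}S_j)\,\hat\Gamma^{-1}.$$
By independence and summation of the geometric series,
$$\mathbb E\tilde\Omega=\Gamma^{-1}-(I-\hat\Gamma^{-1}\Gamma)^{q+1}\Gamma^{-1}=\Gamma^{-1}+O(r^{q+1}).$$

Write $S_j=\Gamma+E_j$. For fixed vectors $u$ and $v$,
$$\mathbb E(u^\top E_jv)^2\le C\|u\|^2\|v\|^2/n,\qquad \mathbb E\|E_jv\|^2\le C\|v\|^2p/n.$$
An entry of $\tilde\Omega-\mathbb E\tilde\Omega$ is a sum of boundedly many products. Each contains $i\in\{1,\dots,q\}$ distinct matrices $E_j$, separated by fixed matrices of bounded norm. Apply the first bound to the leftmost $E_j$ and the second to the others. The second moment of the product is at most $Cn^{-1}(p/n)^{i-1}$.

Since $\theta_0=-(\Gamma^{-1})_{12}/(\Gamma^{-1})_{22}$ and the denominator is at least $1/2$, the estimator $-\tilde\Omega_{12}/\max\{\tilde\Omega_{22},1/2\}$ has the stated rate.

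*Part (b).* The conditions imply that $h_n=(p/n)^{1/d}$, and that $h_n^2$ exceeds $n^{-1/(d+2)}$ by a power of $n$. Let $0<\delta<(a-b)/2$ be small, and take $h=n^{-\delta/d}h_n\ge n^{-1/(d+2)}$.

For each nuisance, use $q+1$ batches of size $s\asymp nh^d=pn^{-\delta}$. The matrix $\bar\Sigma$ has the structure required for the pilot, so one batch gives $\hat\Sigma$ with $\|\hat\Sigma-\bar\Sigma\|\le Cr$. Run $q$ steps of the dense version of (3), with $\hat\Sigma^{-1}$ in place of $\Lambda^{-2}$.

The contraction factor in (15) is now $Cr$. With $\lambda=1+p/s$, induction gives
$$\mathbb E\|\Delta_j\|^2\le C\lambda^j,\qquad \|\mathbb E\Delta_q\|\le C(h+r^q),\qquad \operatorname{Cov}(\Delta_q)\preceq C\lambda^{q-1}I/s.$$
As in (16), the remainder is $O_p(h^2+r^{2q}+\lambda^qs^{-1/2})$. The estimated scores have conditional variance $O_p(\lambda^{2q})$. Since $s\ge cn^{2/(d+2)}$, the estimator (4) with box weights has error
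$$O_p\big(n^{-2\delta/d}h_n^2+r^{2q}+n^{q\delta}n^{-1/(d+2)}\big).$$
Here $r^2\le Cn^{-(a-b)/2}\log n$. Choose $q$ so that $r^{2q}\le1/n$, and then choose $\delta$ small enough. Each of the three terms is then smaller than $h_n^2$ by a power of $n$. ∎
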